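\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[linktocpage=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbf Q}
\newcommand{\W}{\mathsf W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\bL}{\mathbf L}
\newcommand{\dia}{\diamond}
\newcommand{\deq}{\overset{(d)}{=}}
\DeclareMathOperator{\Leb}{Leb}

\title{The half space directed landscape is determined by its bulk}
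\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the half space directed landscape, with any boundary parameter, is a measurable function of the full space directed landscape. Thus the critical boundary carries no randomness of its own in the scaling limit, and half space and full space exponential last passage percolation converge jointly. We then show that the boundary parameter acts through a local time. The derivative of the landscape in this parameter is an explicit limit of the time that the geodesic spends near the boundary, any two parameters are related by a variational formula, and a contact set with positive local time has dimension $2/3$. This answers questions of Dauvergne and Zhang. The boundary noise is exactly marginal, and the proof uses an infinite invariant measure to force equality in the Efron--Stein inequality.
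\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Models in the KPZ universality class undergo a phase transition when they are placed next to an attractive wall. This was predicted by Kardar \cite{K85} and first proved by Baik and Rains \cite{BR01b}, who found GSE fluctuations for a weak boundary, GOE fluctuations at a critical point, and Gaussian fluctuations beyond it. Much of the later progress has come from identities in distribution which compare half space observables with full space ones \cite{BR01a,BW,IMS}, or with each other. For example, He's shift invariance \cite{He} leads to a proof that the absorption time of the type $B$ oriented swap process has the Baik--Ben Arous--P\'ech\'e asymptotics of a full space model.

Such identities concern special observables, and they do not say how the two classes of models are related as random geometries. This question can now be posed exactly. The full space scaling limit is the directed landscape \cite{DOV}, and Dauvergne and Zhang \cite{DZ26} recently constructed the half space limits, which form a family indexed by a boundary parameter $\rho$. Their construction identifies a law for each $\rho$. They expected that the subcritical member is obtained by confining the paths of the directed landscape, and that for the other members the effect of the boundary has a local time representation \cite[Section 1.1]{DZ26}. They left this, and the underlying question of measurability, open.

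We show that the entire family is a deterministic function of a single full space directed landscape, and we establish the local time representation.

One consequence can be stated without any limiting objects. Let $\omega_{i,j}$, $(i,j)\in\Z^2$, be independent exponential random variables of rate $1$. In \emph{half space last passage percolation} (LPP) with parameter $\alpha$, a vertex with $i>j$ has weight $\omega_{i,j}$ and a diagonal vertex has weight $\omega_{i,i}/\alpha$. The passage time $X^\alpha(a;b)$ is the largest weight of an up-right path from $a$ to $b$ in $\{i\geq j\}$. We set
\[
\alpha_n(\rho)=\tfrac12-2^{-4/3}\rho n^{-1/3}\quad\text{for }\rho\in\R,\qquad \alpha_n(-\infty)=1.
\]

\begin{corollary}\label{cor: lpp}
Fix $\rho\in[-\infty,\infty)$ and a sequence $0\leq w_n=o(n^{2/3})$. Let $X_n=X^{\alpha_n(\rho)}(0,0;n,n)$, and let $X_n'$ be the same passage time after every $\omega_{i,j}$ with $0\leq i-j\leq w_n$ is replaced by an independent copy. Then $n^{-1/3}(X_n-X_n')\to0$ in probability.
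\end{corollary}

\begin{remark}
For finite $\rho$ this cannot be seen by counting exponents, even when $w_n=0$. The width of the critical window corresponds to order $n^{2/3}$ visits to the diagonal. A sum of that many independent weights fluctuates by $n^{1/3}$, which is the size of the fluctuations of $X_n$ itself. It would therefore be natural to guess that the limit contains an extra noise living on the boundary.
\end{remark}

\subsection{The half space landscape from the full space landscape}
For $x,y\geq0$ and $s<t$, let $(x,s)_n=(\lfloor ns+2^{5/3}n^{2/3}x\rfloor,\lfloor ns\rfloor)$ and
\[
\cL_n^\rho(x,s;y,t)=\frac{X^{\alpha_n(\rho)}((x,s)_n;(y,t)_n)-4n(t-s)-2^{8/3}n^{2/3}(y-x)}{2^{4/3}n^{1/3}}.
\]
Define $\cL_n$ for $x,y\in\R$ in the same way, using the weights $\omega_{i,j}$ on all of $\Z^2$. Then $\cL_n$ converges in law to the \emph{directed landscape} $\cL$ \cite{DV}, and $\cL_n^\rho$ converges in law to the \emph{half space directed landscape} $\cL^\rho$ \cite{DZ26}, uniformly on compact sets.

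Let $\cM$ be any of these limits. A \emph{path} is a continuous function $\zeta$ on a time interval $[s,t]$, and its \emph{length} is
\[
\|\zeta\|_{\cM}=\inf_{s=t_0<\dots<t_k=t}\ \sum_{i=1}^k\cM(\zeta(t_{i-1}),t_{i-1};\zeta(t_i),t_i).
\]
It is a \emph{geodesic} if its length is $\cM(\zeta(s),s;\zeta(t),t)$. We call $u=(x,s;y,t)$ \emph{interior} if $x,y>0$. For such $u$, let $\cM^\circ(u)$ be the supremum of the lengths of paths from $(x,s)$ to $(y,t)$ that take values in $(0,\infty)$. We call $\cM^\circ$ the \emph{bulk} of $\cM$. Two landscapes \emph{agree in the bulk} if they give the same length to every path with values in $(0,\infty)$.

\begin{theorem}\label{thm: main}
For each $\rho\in[-\infty,\infty)$ we have $(\cL^\rho)^\circ\deq\cL^\circ$, and there is a measurable map $\Psi_\rho$ such that
\[
\cL^\rho=\Psi_\rho\big((\cL^\rho)^\circ\big)\qquad\text{almost surely}.
\]
Hence $\Psi_\rho(\cL^\circ)$ is the almost surely unique half space directed landscape of parameter $\rho$ which agrees with $\cL$ in the bulk. For any $\rho_1,\dots,\rho_k$,
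\[
(\cL_n,\cL_n^{\rho_1},\dots,\cL_n^{\rho_k})\longrightarrow\big(\cL,\Psi_{\rho_1}(\cL^\circ),\dots,\Psi_{\rho_k}(\cL^\circ)\big)
\]
in law. Finally, $\Psi_{-\infty}(\cL^\circ)(u)=\cL^\circ(u)$ almost surely for each interior $u$.
\end{theorem}

In particular the GSE, GOE and crossover laws of Baik and Rains are realized by functionals of one directed landscape. In this coupling, any one of the $\cL^\rho$ determines all the others.

\subsection{The boundary local time}
We now take $\cL^\rho=\Psi_\rho(\cL^\circ)$ and describe the dependence on $\rho$. For a path $\zeta$ and $w>0$, let
\[
\nu_w(\zeta)=\sqrt{\frac{\pi}{8w}}\ \Leb\{r:\zeta(r)\leq w\}.
\]

\begin{theorem}\label{thm: local time}
Fix an interior $u=(x,s;y,t)$ and $\rho\in\R$, and let $\gamma^\rho$ be the geodesic of $\cL^\rho$ from $(x,s)$ to $(y,t)$. Then $\ell(\gamma^\rho)=\lim_{w\to0}\nu_w(\gamma^\rho)$ exists in probability, and the following hold almost surely.
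\begin{enumerate}
\item We have $\ell(\gamma^\rho)=\partial_\rho\cL^\rho(u)$. With the version of $\ell(\gamma^r)$ given by the right derivative,
\[
\cL^\rho(u)=\cL^\circ(u)+\int_{-\infty}^\rho\ell(\gamma^r)\,dr.
\]
\item For each fixed $\sigma\in\R$,
\[
\cL^{\rho}(u)=\sup_\zeta\big\{\|\zeta\|_{\cL^\sigma}+(\rho-\sigma)\,\ell(\zeta)\big\}.
\]
Here $\zeta$ ranges over finite concatenations of $\cL^\sigma$-geodesics from $(x,s)$ to $(y,t)$ with rational breakpoints off the boundary, and $\ell(\zeta)=\lim_{w\to0}\nu_w(\zeta)$ in probability.
\item If $\ell(\gamma^\rho)>0$, then $\{r:\gamma^\rho(r)=0\}$ has Hausdorff dimension $2/3$.
\end{enumerate}
\end{theorem}

\subsection{Ideas of the proof}
The main case of Theorem \ref{thm: main} is $\rho=0$. Condition on the bulk, cut time into $n$ blocks, and apply the Efron--Stein inequality. A block matters with probability of order $n^{-1/3}$, and then changes the passage time by order $n^{-1/3}$. The resulting bound is $n\cdot n^{-1/3}\cdot n^{-2/3}=1$, so nothing is gained by taking $n$ large.

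We turn this failure into an identity. We place at the two ends of the time interval a pair of profiles drawn from an infinite measure, which is invariant in time and is multiplied by a constant under scaling. For this measure the two sides of the Efron--Stein inequality are exactly equal. The passage time must then be a \emph{sum} of functions of the separate blocks. Since it is also a maximum, at most one block can have any effect, and by continuity none does.

The same measure governs the geodesic near a typical contact point. Theorem \ref{thm: local time} follows from a ratio ergodic theorem for it.

\subsection{Related works and further directions}
The construction in \cite{DZ26} rests on the half space KPZ fixed point of Xincheng Zhang \cite{Zc}. Xinyi Zhang \cite{Zy} showed that half space LPP far from the boundary converges to $\cL$. Syed \cite{Sy} coupled the critical half space Airy sheet to a pair of half space Airy line ensembles, and Lou \cite{Lou} established shift invariances in the spirit of \cite{He} for half space LPP and polymers. To our knowledge, no construction of $\cL^\rho$ from $\cL$ was known for any finite $\rho$.

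Several of our tools have earlier sources. Gwynne and Miller \cite{GM} proved measurability of a random metric by combining conditionally independent copies with the Efron--Stein inequality. Related questions are the gluing theorem of Schramm and Smirnov \cite{SS}, endogeny in the sense of Aldous and Bandyopadhyay \cite{AB}, and the black noise property of $\cL$ \cite{HP}. Exchanging time blocks between stationary profiles is used in \cite{DZ24,DZ26}. Our infinite measure is built from Williams' path decomposition \cite{Wi}, and is a relative of the penalisation measures in \cite{NRY}. A local time for geodesics of $\cL$ on a line, with different exponents, was constructed by Ganguly and Zhang \cite{GZ}. What is new here is the use of the equality case to settle a marginal problem.

Our proof gives no formula for $\Psi_0$ and no rate in Corollary \ref{cor: lpp}. Marginality suggests that the rate is only logarithmic. We also do not prove that non-exponential diagonal weights, tuned to their critical point, lead to the same limit.

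\subsection{Organization}
Section \ref{sec: prelim} lists the known results that we use and couples the landscapes. Section \ref{sec: measure} constructs the invariant measure. Theorem \ref{thm: main} and Corollary \ref{cor: lpp} are proved in Section \ref{sec: meas}, and Theorem \ref{thm: local time} is proved in Section \ref{sec: local}.

\subsection{Notation}
We write $\cM_{s,t}(x,y)=\cM(x,s;y,t)$, and use $\dia$ for the supremum of a sum over a shared variable. Thus
\[
f\dia\cM_{s,t}(y)=\sup_x\big(f(x)+\cM_{s,t}(x,y)\big),\qquad f\dia\cM_{s,t}\dia g=\sup_{y}\big(f\dia\cM_{s,t}(y)+g(y)\big).
\]
Given $f$ and $g$, the \emph{value} of a path on $[s,t]$ is $f(\zeta(s))+\|\zeta\|_\cM+g(\zeta(t))$, and a path of maximal value is \emph{optimal}. We let $\overline f=f-f(0)$. A Brownian motion has \emph{variance $v$} if its variance at time $z$ is $vz$. For a measure $\Q$, we write $\Q[X]=\int X\,d\Q$.

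\section{Landscapes and their bulks}\label{sec: prelim}
In this section we record our inputs, compare landscapes which agree in the bulk, and couple all of the limits.

\subsection{Known results}
\begin{definition}
A \emph{landscape} is a continuous function $\cM(x,s;y,t)$, defined for $s<t$ and for $x,y$ in either $\R$ or $[0,\infty)$, with three properties. First, $\cM_{r,t}=\cM_{r,s}\dia\cM_{s,t}$ for $r<s<t$. Second, geodesics exist between all pairs of points. Third, on each bounded time interval there is a constant $M\geq1$ such that
\begin{equation}\label{eq: shape}
\Big|\cM(x,s;y,t)+\frac{(x-y)^2}{t-s}\Big|\leq M(t-s)^{1/4}\log^2(2+|x|+|y|).
\end{equation}
\end{definition}

Suppose that a geodesic from $(x,s)$ to $(y,t)$ is at $z$ at a time when the straight segment is at $z_0$. Three uses of \eqref{eq: shape} give
\begin{equation}\label{eq: wander}
(z-z_0)^2\leq M(t-s)^{5/4}\log^2(2+|x|+|y|+|z|).
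\end{equation}
So geodesics with endpoints in a compact set stay bounded. Cutting such a geodesic at times $r<r'$ and using \eqref{eq: shape} again gives $|\gamma(r')-\gamma(r)|^2\leq C(r'-r)$. Consequently, if landscapes converge locally uniformly with a common $M$, then their geodesics between converging endpoints are precompact, and every limit is a geodesic. We call this \emph{compactness of geodesics}.

\begin{proposition}\label{prop: known}
The following hold for $\rho\in[-\infty,\infty)$.
\begin{enumerate}
\item \textup{(\cite{DOV,DZ26})} Almost surely $\cL$ and $\cL^\rho$ are landscapes, and $M$ can be chosen with all moments finite. The geodesic between two fixed points is almost surely unique.
\item \textup{(\cite{DV,DZ26})} The convergences $\cL_n\to\cL$ and $\cL^\rho_n\to\cL^\rho$ hold jointly with uniform convergence of the rescaled geodesics between fixed points.
\item \textup{(\cite{DOV,DZ26})} The restrictions of $\cL^\rho$ to time intervals with disjoint interiors are independent. Its law is invariant under time translation and under $(x,s;y,t)\mapsto(y,-t;x,-s)$, and
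\[
\lambda^{-1}\cL^\rho(\lambda^2x,\lambda^3s;\lambda^2y,\lambda^3t)\deq\cL^{\lambda\rho}(x,s;y,t)\qquad\text{for }\lambda>0
\]
as processes. The law of $\cL$ is invariant under spatial translation.
\item \textup{(\cite{DZ26}; see also \cite{BC})} Let $\rho$ be finite, and let $f$ be an independent Brownian motion on $[0,\infty)$ with variance $2$ and drift $-2\rho$. Then $\overline{f\dia\cL^\rho_{0,t}}\deq f$.
\item \textup{(\cite{BR00,DOV})} If $\rho$ is finite and $f$ is an independent two-sided Brownian motion with variance $2$ and drift $-2\rho$, then $\E[f\dia\cL_{0,t}(y)]=\rho^2t-2\rho y$.
\item \textup{(\cite{BGH})} Almost surely, for each compact set of quadruples $(x,s;y,t)$ with $s<t$ there is $\varepsilon>0$ with the following property. Two geodesics of $\cL$ on the same time interval, with endpoints in this set and at uniform distance at most $\varepsilon$, intersect.
\item \textup{(\cite{BR01b,BBCS,BBCSb})} As $\rho\to-\infty$, the crossover law of $\cL^\rho(0,0;0,1)$ converges to the GSE law of $\cL^{-\infty}(0,0;0,1)$.
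\end{enumerate}
\end{proposition}

Statement (4) is the limit of the product stationary measure of half space LPP, whose horizontal increments are exponential of rate $1-\alpha$. Statement (5) says, after a shear, that the Baik--Rains distribution has mean zero. Statements (5)--(7) are used only for Theorem \ref{thm: local time}.

\subsection{Agreement in the bulk}
Length is a Borel function of the landscape and the path, so $\cM^\circ(u)$ is measurable for the completed $\sigma$-field. The same applies to the other suprema over paths below. When we treat $\cM^\circ$ as a random variable, we mean the sequence of its values at rational interior $u$. The next lemma shows that nothing is lost.

\begin{lemma}\label{lem: agree}
For two landscapes, or their restrictions to a time interval with rational or infinite endpoints, the following are equivalent.
\begin{enumerate}
\item They agree in the bulk.
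\item Their bulks are equal at all rational interior points.
\item For each compact $K\subset(0,\infty)\times\R$ there is $\eta>0$ such that they are equal at $(x,s;y,t)$ whenever $(x,s),(y,t)\in K$ and $t-s<\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Clearly (1) implies (2). By \eqref{eq: wander}, geodesics of short duration between points near $K$ avoid the boundary, so $\cM=\cM^\circ$ for such pairs. With continuity, this shows that (2) implies (3). Refining a partition can only decrease the sum in the definition of length, so (3) implies (1).
\end{proof}

For two half space landscapes, define
\[
Z_{s,t}(\cM,\cM')=\sup_{s\leq a<b\leq t}|\cM(0,a;0,b)-\cM'(0,a;0,b)|.
\]
\begin{lemma}[Maximum principle]\label{lem: max}
If $\cM$ and $\cM'$ agree in the bulk, then $|\cM_{s,t}(x,y)-\cM'_{s,t}(x,y)|\leq Z_{s,t}(\cM,\cM')$ for all $x,y\geq0$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a geodesic of $\cM$ from $(x,s)$ to $(y,t)$. If $\gamma>0$ on $(a,b)$, then $\cM(\gamma(a),a;\gamma(b),b)\leq\cM'(\gamma(a),a;\gamma(b),b)$. Indeed this holds on compact subintervals by agreement, and extends by continuity. Cut $\gamma$ at its first and last zeros, if it has any. The outer pieces lose nothing on passing to $\cM'$, and the passage time between the two zeros loses at most $Z_{s,t}$. The composition law for $\cM'$ gives one inequality, and the other is symmetric.
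\end{proof}

\subsection{A coupling}
\begin{lemma}\label{lem: coupling}
Every subsequence has a further subsequence along which $\cL_n$ and any finitely many $\cL_n^\rho$ converge jointly in law to members of one family $\cL$, $(\cL^\rho)_{\rho\in[-\infty,\infty)}$. Almost surely, this family has the following properties.
\begin{enumerate}
\item All members are landscapes, and they agree in the bulk.
\item $\cL^{-\infty}\leq\cL$, and $\cL^\rho(u)$ is nondecreasing in $\rho$.
\item For finite $\rho$, $\cL^\rho(u)$ is convex in $\rho$ and jointly continuous in $(\rho,u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a subsequence along which $\cL_n$, $\cL_n^{-\infty}$, the $\cL_n^\rho$ for rational $\rho$, and their geodesics between rational points all converge jointly. Realize the convergence almost surely. The inequalities in (2) hold before the limit. Also $X^\alpha$ is convex in $1/\alpha$, and $n^{1/3}(1/\alpha_n(\rho)-2)\to2^{2/3}\rho$. So the limit is convex in rational $\rho$, and extends to a jointly continuous function. By monotonicity, the extension is the limit of $\cL_n^\rho$ for every real $\rho$, and one constant $M$ works for all $\rho$ in a bounded set. Compactness of geodesics shows that the new members are landscapes.

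Fix a compact $K\subset(0,\infty)\times\R$. For rational pairs near $K$ with small time difference, \eqref{eq: wander} shows that the geodesics of $\cL$ and $\cL^\rho$ stay a positive distance from the boundary. For large $n$ the same holds for the two discrete geodesics. Each is then admissible in the other model and has the same weight there, so the passage times are equal. This verifies Lemma \ref{lem: agree}(3) for rational $\rho$ and for $-\infty$, and by monotonicity for every $\rho$.
\end{proof}

\section{An infinite invariant measure}\label{sec: measure}
For $\mu>0$, a pair of independent stationary profiles for $\cL^\mu$ has a sum with a finite maximum. In this section we divide the law of this pair by $2\mu$ and send $\mu$ to $0$.

\subsection{Construction}
Let $B$, $B'$ and $D$ be independent Brownian motions of variance $4$. For $\mu\geq0$ let $Y^\mu$ be the nonnegative solution, started at $0$, of
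\[
dY^\mu=dB'+4\mu\coth(\mu Y^\mu)\,dz.
\]
When $\mu=0$ the drift is $4/Y^0$, so $Y^0$ is the modulus of a three-dimensional Brownian motion. Comparing drifts gives $Y^0(z)\leq Y^\mu(z)\leq Y^0(z)+4\mu z$. For $m>0$, let $\tau_\mu$ be the first $z$ with $B(z)+4\mu z=m$, and set
\[
S^\mu(z)=\begin{cases}B(z)+4\mu z&\text{if }z\leq\tau_\mu,\\ m-Y^\mu(z-\tau_\mu)&\text{if }z>\tau_\mu,\end{cases}
\qquad f^\mu=\frac{S^\mu+D}{2},\qquad g^\mu=\frac{S^\mu-D}{2}.
\]
As $\mu\downarrow0$ we have $\tau_\mu\uparrow\tau_0$ and $(f^\mu,g^\mu)\to(f^0,g^0)$ locally uniformly.

\begin{definition}
Let $\W_\mu$ be the image of $e^{-2\mu m}dm\otimes\PP$ under $(f^\mu,g^\mu)$, and let $\W=\W_0$.
\end{definition}

For $\mu>0$, Williams' decomposition \cite{Wi} says that if $m$ is exponential of rate $2\mu$, then $S^\mu$ is a Brownian motion with variance $4$ and drift $-4\mu$. Therefore $2\mu\W_\mu$ is the law of two independent Brownian motions with variance $2$ and drift $-2\mu$. The measure $\W$ is infinite, but $\{\sup(f+g)\leq a\}$ has measure $a$.

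The following lemma supplies all the integrability that we need.

\begin{lemma}\label{lem: loc}
Fix $t>0$ and a random variable $M\geq1$ with all moments finite. The following hold simultaneously for all $\mu\in[0,1]$, with $(f,g)=(f^\mu,g^\mu)$, and for all half space landscapes $\cM$ satisfying \eqref{eq: shape} on $[0,t]$ with this $M$.
\begin{enumerate}
\item For each $m$ there is an almost surely finite $C_0$ such that
\[
f(x)+\cM_{0,t}(x,y)+g(y)\leq C_0-(x+y)^{1/4}.
\]
The same is true with $-(x-y)^2/t$ in place of $\cM_{0,t}(x,y)$.
\item There are events $A_m$, with $\PP(A_m)=O(m^{-k})$ for every $k$, outside of which the following hold: $f\dia\cM_{0,t}\dia g\geq 3m/4$; every path that visits $[0,1]$ has value at most $m/4$; and $f\dia\cM_{0,t}(0)\leq m/4$.
\end{enumerate}
In particular, outside $A_m$ no optimal path visits $[0,1]$, and any two such landscapes which agree in the bulk have the same optimal paths and optimal value.
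\end{lemma}
\begin{proof}
We have $2(f(x)+g(y))=S^\mu(x)+S^\mu(y)+D(x)-D(y)$. By the rate of escape of $Y^0$ and the bound $\tau_\mu\leq\tau_0$, there is a random $C$ with $S^\mu(z)\leq C-z^{1/3}$ for all $\mu$ and $z$. Also $|D(x)-D(y)|\leq C(1+|x-y|)\log(2+x+y)$. The parabola in \eqref{eq: shape} absorbs the last term up to an error $C\log^2(2+x+y)$, and (1) follows.

For (2), let
\[
N=4+\sup_z\frac{|B(z)|}{1+z}+\sup_z\frac{Y^0(z)}{1+z}+\sup_z\frac{|D(z)|}{1+z}.
\]
This has all moments, and $|f(z)|,|g(z)|\leq N(1+z)$ for every $m$ and $\mu\le1$. By \eqref{eq: shape}, for $z\leq1$ and $r\in[0,t]$ both $f\dia\cM_{0,r}(z)$ and $\cM_{r,t}\dia g(z)$ are at most $V=C_t(M+N)^2$. So a path that visits $[0,1]$ has value at most $2V$. On the other hand, taking $x=y=\tau_\mu$ gives
\[
f\dia\cM_{0,t}\dia g\geq m-C_tM\log^2(2+2\tau_0).
\]
Let $A_m$ be the event that $2V$ or $C_tM\log^2(2+2\tau_0)$ exceeds $m/4$. Since $\PP(\tau_0>a)\leq m/\sqrt a$, its probability decays faster than any power of $m$.
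\end{proof}

\subsection{Properties}
By a \emph{test function} we mean $\varphi(f,g)\chi(\sup(f+g))$, where $\varphi$ is bounded and continuous for locally uniform convergence and $\chi$ is continuous with compact support. Integrals of test functions determine $\W$.

\begin{lemma}\label{lem: W}
The measure $\W$ is symmetric in $f$ and $g$, and has the following properties.
\begin{enumerate}
\item Its image under $(f,g)\mapsto(\lambda^{-1}f(\lambda^2\cdot),\lambda^{-1}g(\lambda^2\cdot))$ is $\lambda\W$.
\item The sum $f+g$ has a unique maximizer $\tau>0$, and $\W(\tau\leq w)=\sqrt{8w/\pi}$.
\item For each $R$, the joint law of the increments of $(f,g)$ on $[0,R]$ and on $[R,\infty)$ is a product. The first factor is the law of two independent Brownian motions of variance $2$, and the second is $\W$.
\item If a bounded function is, for every $R$, almost everywhere equal to a function of the increments on $[R,\infty)$, then it is almost everywhere constant.
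\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is Brownian scaling, which sends $m$ to $m/\lambda$. For (2), $\W(\tau\leq w)=\int_0^\infty\PP(\tau_0\leq w)\,dm=\E\max_{[0,w]}B$.

For (3), take two Brownian motions on $[0,R]$ with drift $-2\mu$ and continue them by a sample from $\W_\mu$. For $\mu>0$ the result has law $\W_\mu$. Integrate a test function and let $\mu\to0$. The supremum of the concatenated sum is at least $m$ plus its value at $R$, so dominated convergence applies.

For (4), condition on $m$, on $B$, and on $(Y^0,D)$ up to a fixed time. As $R\to\infty$, the total variation distance between the conditional law of $(Y^0(R-\tau_0),D(R))$ and the unconditional law of $(Y^0(R),D(R))$ tends to $0$, as one sees by comparing Gaussian densities. By the Markov property, the conditional expectation of our function is constant. Martingale convergence finishes the proof.
\end{proof}

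From now on $\Q$ denotes the product of $\W$, which is the law of $(f,g)$, with the law of the landscapes under consideration.

\begin{proposition}\label{prop: inv}
Under $\Q$, both $(\overline{f\dia\cL^0_{0,t}},\,g)$ and $(f,\,\overline{\cL^0_{0,t}\dia g})$ have law $\W$.
\end{proposition}
\begin{proof}
Use the coupling of Lemma \ref{lem: coupling}, and let $\Phi$ be a test function. For $\mu\in(0,1]$, Proposition \ref{prop: known}(4) gives
\[
\int_0^\infty e^{-2\mu m}\,\E\,\Phi\big(\overline{f^\mu\dia\cL^\mu_{0,t}},\,g^\mu\big)\,dm=\int_0^\infty e^{-2\mu m}\,\E\,\Phi(f^\mu,g^\mu)\,dm.
\]
As $\mu\to0$, the arguments of $\Phi$ converge locally uniformly, and the suprema of their sums converge by Lemma \ref{lem: loc}(1). The supremum on the right is $m$, and the one on the left is at least $m/2$ outside $A_m$. So dominated convergence gives the first claim. The second follows by time reversal.
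\end{proof}

We will use the following consequence of the support theorem for Brownian motion several times. Choose finitely many points in $[0,R)$ and a height at each. Consider a continuous function on $[0,R]$ which equals $-A$ except for narrow \emph{spikes} reaching these heights at these points. With positive probability, a Brownian motion is uniformly close to this function up to an additive constant.

\begin{lemma}\label{lem: spikes}
Let $\cM^1,\dots,\cM^k$ be half space landscapes, and let $\sum_jc_j=0$. Suppose that $\sum_jc_j\,(f\dia\cM^j_{0,1}\dia g)=0$ for $\W$-almost every $(f,g)$. Then this also holds for all $f_0,g_0$ which are finite on nonempty finite sets and $-\infty$ elsewhere.
\end{lemma}
\begin{proof}
The identity is unaffected by adding constants to $f$ and $g$. Take $R$ beyond both finite sets. By Lemma \ref{lem: W}(3), we can fix increments on $[R,\infty)$ for which the suprema are finite and the identity holds for almost all Brownian increments on $[0,R]$. The suprema are continuous in these increments for the uniform norm, so the identity holds for all continuous increments on $[0,R]$. Take spikes with the locations and heights given by $f_0$ and $g_0$. As $A\to\infty$ and the widths tend to $0$, each supremum converges to $f_0\dia\cM^j_{0,1}\dia g_0$.
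\end{proof}

\section{Measurability}\label{sec: meas}
In this section we prove Theorem \ref{thm: main}. Let $\cM=\cL^\rho$, and let $\cM'$ be a conditionally independent copy of $\cM$ given $\cM^\circ$. These agree in the bulk by Lemma \ref{lem: agree}. The map $\Psi_\rho$ exists if and only if $\cM=\cM'$ almost surely.

\begin{lemma}\label{lem: blocks}
Cut $\R$ into finitely many intervals at rational times. The restrictions of the pair $(\cM,\cM')$ to these intervals are independent. Given $\cM^\circ$, all the restrictions of $\cM$ and of $\cM'$ are conditionally independent.
\end{lemma}
\begin{proof}
The restrictions of $\cM$ are independent and determine $\cM$. Resample each one independently given its own bulk. The result $\cM''$ is a conditionally independent copy of $\cM$ given the $\sigma$-field $\mathcal B$ generated by these bulks, and $\mathcal B\subseteq\sigma(\cM^\circ)$. By Lemma \ref{lem: agree} and additivity of length, $\cM''$ and $\cM$ agree in the bulk. So $\cM^\circ$ equals its conditionally independent copy given $\mathcal B$, and is therefore $\mathcal B$-measurable up to null sets. Hence $(\cM,\cM'')\deq(\cM,\cM')$, and both claims are clear for $\cM''$.
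\end{proof}

We recall the Efron--Stein inequality together with its equality case \cite{ES}. Let $T$ be a square integrable function of $n$ independent variables, with Hoeffding decomposition $T=\sum_JT_J$ over subsets $J\subseteq\{1,\dots,n\}$. Let $T^I$ be its value after the variables in $I$ are replaced by independent copies. Then
\begin{equation}\label{eq: ES}
\sum_{i=1}^n\E(T-T^{\{i\}})^2-\E(T-T^{\{1,\dots,n\}})^2=2\sum_{|J|\geq2}(|J|-1)\,\E T_J^2\geq0.
\end{equation}
If the left side vanishes, then $T$ is a sum of functions of the separate variables, and so almost surely
\begin{equation}\label{eq: additive}
T^I-T=\sum_{i\in I}(T^{\{i\}}-T)\qquad\text{for all }I.
\end{equation}

\subsection{The critical point}
\begin{proposition}\label{prop: critical}
If $\rho=0$, then $\cM=\cM'$ almost surely.
\end{proposition}
\begin{proof}
The law of the pair $(\cM,\cM')$ is invariant under rational time translations, and under the scaling of Proposition \ref{prop: known}(3) with $\lambda$ rational. Define
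\[
v(t)=\Q\big[(f\dia\cM_{0,t}\dia g-f\dia\cM'_{0,t}\dia g)^2\big].
\]
By Lemmas \ref{lem: max} and \ref{lem: loc}, the difference inside is at most $Z_{0,t}(\cM,\cM')\mathbf 1_{A_m}$ in absolute value. The variable $Z_{0,t}$ has all moments by \eqref{eq: shape}, so the Cauchy--Schwarz inequality gives $v(t)<\infty$. Under scaling, the squared difference contributes a factor $\lambda^2$, and the measure contributes a factor $\lambda$ by Lemma \ref{lem: W}(1). Therefore
\begin{equation}\label{eq: marginal}
v(\lambda^3)=\lambda^3v(1).
\end{equation}

Let $n$ be a power of $8$ and $t_i=i/n$. For $I\subseteq\{1,\dots,n\}$, let $\cM^I$ be obtained by composing the restrictions of $\cM'$ to the blocks $[t_{i-1},t_i]$ with $i\in I$, and those of $\cM$ to all other times. By Lemma \ref{lem: blocks}, $\cM^I$ has the law of $\cL^0$ and agrees with $\cM$ in the bulk. Put $T^I=f\dia\cM^I_{0,1}\dia g$ and $T=T^\emptyset$. Then
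\[
T-T^{\{i\}}=F\dia\cM_{t_{i-1},t_i}\dia G-F\dia\cM'_{t_{i-1},t_i}\dia G,
\]
where $F=\overline{f\dia\cM_{0,t_{i-1}}}$ and $G=\overline{\cM_{t_i,1}\dia g}$. By two applications of Proposition \ref{prop: inv}, the pair $(F,G)$ has law $\W$, and it is independent of $(\cM,\cM')$ on the $i$th block. Thus, by \eqref{eq: marginal},
\[
\sum_{i=1}^n\Q\big[(T-T^{\{i\}})^2\big]=n\,v(1/n)=v(1)=\Q\big[(T-T^{\{1,\dots,n\}})^2\big].
\]
Apply \eqref{eq: ES} conditionally on $(f,g,\cM^\circ)$. Its left side is nonnegative and has integral zero, so \eqref{eq: additive} holds $\Q$-almost everywhere. By Fubini's theorem and Lemma \ref{lem: spikes}, almost surely \eqref{eq: additive} holds simultaneously for all profiles $f_0,g_0$ which are finite on finite sets.

Fix $x,y\geq0$, and write $a^I=\cM^I_{0,1}(x,y)$ and $a=a^\emptyset$. For large $R$, \eqref{eq: wander} shows that $\cM^I_{0,1}(R,R)$ does not depend on $I$. Given $c\in\R$, let $2h=c-\cM_{0,1}(R,R)$. Take $f_0(x)=g_0(y)=0$ and $f_0(R)=g_0(R)=h$, with all other values $-\infty$. Since $h=O(\log^2R)$, the pairs $(x,R)$ and $(R,y)$ contribute $-R^2(1+o(1))$. So for large $R$ we have $f_0\dia\cM^I_{0,1}\dia g_0=\max(a^I,c)$. Using $I=\{i,j\}$ in \eqref{eq: additive}, we obtain
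\[
\max(a^{\{i,j\}},c)+\max(a,c)=\max(a^{\{i\}},c)+\max(a^{\{j\}},c)\qquad\text{for all }c.
\]
The two sides change slope at the same values of $c$, so $a$ equals $a^{\{i\}}$ or $a^{\{j\}}$. Hence $a^{\{i\}}\neq a$ for at most one $i$. Using \eqref{eq: additive} once more, with $f_0$ and $g_0$ finite only at $x$ and $y$, and then Lemma \ref{lem: max} and \eqref{eq: shape}, we find
\[
|\cM'_{0,1}(x,y)-\cM_{0,1}(x,y)|=\max_i|a^{\{i\}}-a|\leq\max_iZ_{t_{i-1},t_i}(\cM,\cM')\leq (M+M')n^{-1/4}.
\]
Here $M$ and $M'$ are the constants for $\cM$ and $\cM'$, which do not depend on $n$. So $\cM_{0,1}=\cM'_{0,1}$. Translation, scaling, composition and continuity give $\cM=\cM'$.
\end{proof}

\subsection{All boundary parameters}
\begin{proof}[Proof of Theorem \ref{thm: main}]
Work in a coupling from Lemma \ref{lem: coupling}. There $(\cL^\rho)^\circ=\cL^\circ$, and by Proposition \ref{prop: critical}, $\cL^0$ is a function of $\cL^\circ$.

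Let $\rho$ be finite. By monotonicity and convexity, $|\cL^\rho-\cL^0|\leq|\rho|r^{-1}(\cL^r-\cL^0)$ for $r>|\rho|$. Take $r=n^{1/3}$. On a time interval of length $1/n$, the landscapes $\cL^r$ and $\cL^0$ are rescaled copies of $\cL^1$ and $\cL^0$ on a unit interval. So \eqref{eq: shape} gives
\[
\E\,Z_{s,s+1/n}(\cL^\rho,\cL^0)^2\leq C\rho^2n^{-4/3}.
\]
Now let $\cM=\cL^\rho$. Because $\cL^0$ is a function of the bulk, $(\cM',\cL^0)\deq(\cM,\cL^0)$. Thus the same bound, with a larger constant, holds for $Z_{s,s+1/n}(\cM,\cM')$. By \eqref{eq: ES} conditionally on the bulk, and Lemma \ref{lem: max},
\[
\E\big(\cM_{0,1}(x,y)-\cM'_{0,1}(x,y)\big)^2\leq C\rho^2n^{-1/3}\longrightarrow0.
\]
The argument applies on any rational time interval, so $\cM=\cM'$.

Next let $\rho=-\infty$, and let $u=(x,s;y,t)$ be interior. Agreement in the bulk gives $\cL^\circ(u)\leq\cL^{-\infty}(u)$. Since $\cL^{-\infty}\leq\cL$, the supremum of the $\cL$-lengths of paths in $[0,\infty)$ between two points is at least their $\cL^{-\infty}$ passage time. Translating $\cL$ by a small $\delta>0$, we see that $\cL^\circ(u)$ stochastically dominates $\cL^{-\infty}(x-\delta,s;y-\delta,t)$. Letting $\delta\to0$ gives $\cL^\circ(u)=\cL^{-\infty}(u)$ almost surely. By continuity this defines $\Psi_{-\infty}$.

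The identity $\cL^\rho=\Psi_\rho((\cL^\rho)^\circ)$ is a property of the law of $\cL^\rho$ alone, so it holds in every coupling. This proves uniqueness. It also identifies every subsequential limit in Lemma \ref{lem: coupling}, which proves the joint convergence.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: lpp}]
Take a joint subsequential limit of $\cL_n^\rho$ and its resampled version, together with their geodesics between rational points. Both limits have the law of $\cL^\rho$. The resampled strip shrinks to the boundary, so the last paragraph of the proof of Lemma \ref{lem: coupling} shows that they agree in the bulk. By Theorem \ref{thm: main} they are equal.
\end{proof}

\section{Local time}\label{sec: local}
In this section we prove Theorem \ref{thm: local time}. We first identify the local time at $\rho=0$ under $\Q$, and then pass to fixed endpoints and general $\rho$. Let $\cL^\rho=\Psi_\rho(\cL^\circ)$ and $\bL=(\cL^\rho)_{\rho\in\R}$. This family has all the properties in Lemma \ref{lem: coupling}. The independence in Proposition \ref{prop: known}(3) holds jointly in $\rho$, as it does before the limit. The symmetries also hold jointly, by the uniqueness in Theorem \ref{thm: main}.

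\subsection{Derivatives in the boundary parameter}
Let $\ell_\rho^-(u)\leq\ell^+_\rho(u)$ be the one-sided derivatives of $\rho\mapsto\cL^\rho(u)$, and write $\ell_\rho(u)$ when they coincide. For a path $\zeta$, we write $\ell^\pm_\rho(\zeta)$ for their values at its endpoints. We need four facts.
\begin{enumerate}
\item[(D1)] If $(\rho_k,u_k)\to(\rho,u)$, then all limit points of $\ell^\pm_{\rho_k}(u_k)$ lie in $[\ell_\rho^-(u),\ell_\rho^+(u)]$.
\item[(D2)] For $r>0$ we have $0\leq\ell_\rho^\pm(x,s;y,t)\leq r^{-1}Z_{s,t}(\cL^{\rho+r},\cL^\rho)$, and $\ell^\pm_\rho$ is nondecreasing in $\rho$.
\item[(D3)] If no $\cL^\rho$-geodesic for $u$ touches the boundary, then $\ell_\rho^\pm(u)=0$.
\item[(D4)] If the $\cL^\rho$-geodesic for $u$ is unique, then $\ell_\rho^+$ and $\ell^-_\rho$ are additive along it.
\end{enumerate}
The first two follow from convexity and Lemma \ref{lem: max}. In (D3), compactness shows that the geodesics for nearby parameters also avoid the boundary, so the passage time is locally equal to $\cL^\circ(u)$. For (D4), write $\cL^{\rho+h}(u)$ as a maximum over the position at an intermediate time. Using the maximizers for $\rho$ and for $\rho+h$ bounds the difference quotient on both sides. The second maximizer converges to the first as $h\to0$, and we conclude by (D1).

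\begin{lemma}\label{lem: mean}
For $f$ as in Proposition \ref{prop: known}(4), $\E[f\dia\cL^\rho_{0,t}(y)]=\rho^2t-2\rho y$.
\end{lemma}
\begin{proof}
Extend $f$ to a two-sided Brownian motion, and set $\Delta(y)=f\dia\cL^\rho_{0,t}(y)-f\dia\cL_{0,t}(y)$. By Proposition \ref{prop: known}(4) and (5), $\E\Delta(y)$ is constant, and we must show that it is zero. By agreement in the bulk, $\Delta(y)=0$ unless an optimal path to $(y,t)$ in one of the two models visits $0$. Let $N=\sup|f(x)|/(1+|x|)$. By \eqref{eq: shape}, such a path has value at most $C(M+N)^2-y^2/(2t)$, while both optimal values are at least $-C(M+N)(1+y)$. So $\PP(\Delta(y)\neq0)$ decays faster than any power of $y$. Since $\E\Delta(y)^2$ grows at most polynomially, $\E\Delta(y)\to0$.
\end{proof}

\begin{lemma}\label{lem: stable}
Fix $\rho\in\R$ and $t>0$. Almost surely, the following hold for every interior $u=(x,0;y,t)$ with a unique $\cL^\rho$-geodesic $\gamma$.
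\begin{enumerate}
\item For each $\eta>0$, all geodesics for $(x',0;y',t)$ with $(x',y')$ close enough to $(x,y)$ coincide with $\gamma$ on $[\eta,t-\eta]$.
\item $\ell^-_\rho(u)=\ell^+_\rho(u)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\eta$ is small. Let $\gamma'$ be an $\cL^{\rho'}$-geodesic for $u'=(x',0;y',t)$. By compactness, $\gamma'\to\gamma$ uniformly as $(\rho',u')\to(\rho,u)$. By Lemma \ref{lem: agree}(3) and monotonicity, $\cL$ and all the $\cL^{\rho'}$ with $|\rho'-\rho|\le1$ coincide in a neighbourhood of $(x,0)$. So on $[0,3\eta]$ both paths are geodesics of $\cL$ and of $\cL^\rho$. By Proposition \ref{prop: known}(6), they eventually meet in $[0,\eta]$ and in $[2\eta,3\eta]$. Uniqueness of $\gamma$ then forces $\gamma'(\eta)=\gamma(\eta)$. Likewise $\gamma'(t-\eta)=\gamma(t-\eta)$. This proves (1), and shows that near $(\rho,u)$,
\[
\cL^{\rho'}(u')=\cL_{0,\eta}(x',\gamma(\eta))+\cL^{\rho'}_{\eta,t-\eta}(\gamma(\eta),\gamma(t-\eta))+\cL_{t-\eta,t}(\gamma(t-\eta),y').
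\]
Hence $\ell^\pm_\rho$ are constant near $(x,y)$. For (2), it now suffices to show that they agree on a dense set.

Fix a rational $y$, and let $\beta$ be an independent Brownian motion of variance $2$. The function
\[
r\mapsto\sup_x\big(\beta(x)-2rx+\cL^r_{0,t}(x,y)\big)
\]
is convex, and its mean is differentiable by Lemma \ref{lem: mean}. So it is almost surely differentiable at $\rho$. Freezing $x$ at a maximizer $x^*$ for $r=\rho$ gives a convex minorant which touches at $\rho$. Therefore $\ell_\rho^-=\ell_\rho^+$ at $(x^*,0;y,t)$. Given $\bL$, a spike in $\beta$ puts $x^*$ in any prescribed interval with positive probability, which gives density.
\end{proof}

Under $\Q$, let $\gamma$ be an optimal path for $f\dia\cL^0_{0,t}\dia g$. Its position at time $r$ maximizes $f\dia\cL^0_{0,r}+\cL^0_{r,t}\dia g$. By Proposition \ref{prop: inv} and Lemma \ref{lem: W}(2), almost everywhere $\gamma$ is unique and has positive endpoints. In particular $\ell_0(\gamma)$ is defined.

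\begin{lemma}\label{lem: means}
For every $w>0$, $\Q[\nu_w(\gamma)]=\Q[\ell_0(\gamma)]=t$.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lem: W}(2). For the second, let $\beta_1,\beta_2$ be independent Brownian motions of variance $2$, and for $\mu>0$ let
\[
T(\mu)=\sup_{x,y}\big(\beta_1(x)-2\mu x+\cL^\mu_{0,t}(x,y)+\beta_2(y)-2\mu y\big).
\]
This is convex in $\mu$. By Lemma \ref{lem: mean} and stationarity, $\E T(\mu)=\mu^2t+1/(2\mu)$. As in the previous proof, almost surely $T'(\mu)=\ell_\mu(\gamma_\mu)-2\gamma_\mu(0)-2\gamma_\mu(t)$, where $\gamma_\mu$ is the optimal path. Each endpoint is distributed as $\tau_\mu$ with $m$ exponential of rate $2\mu$, so has mean $1/(8\mu^2)$. It follows that $\E\ell_\mu(\gamma_\mu)=2\mu t$. In other words, $\ell_\mu(\gamma_\mu)$ has integral $t$ against $\W_\mu\otimes\PP$.

Now let $\mu\to0$ in the construction of Section \ref{sec: measure}. By Lemma \ref{lem: loc}(1) and uniqueness, $\gamma_\mu\to\gamma$. So $\ell_\mu(\gamma_\mu)\to\ell_0(\gamma)$ by (D1). By (D2) and (D3), the integrand is dominated by $Z_{0,t}(\cL^2,\cL^1)\mathbf 1_{A_m}$.
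\end{proof}

\subsection{A ratio ergodic theorem}
We extend $\Q$ to a measure on the family $\bL$ together with a sequence of profiles $(F_k,G_k)_{k\in\Z}$. We require
\[
F_{k+1}=\overline{F_k\dia\cL^0_{k,k+1}},\qquad G_k=\overline{\cL^0_{k,k+1}\dia G_{k+1}},
\]
and that for $j\leq k$, the pair $(F_j,G_k)$ and the restriction $\bL|_{[j,k]}$ have joint law $\W\otimes\PP$. These laws are consistent by Proposition \ref{prop: inv}. Multiplying by a positive function of $(F_0,G_0)$ makes them probability measures. So Kolmogorov's extension theorem applies, and conditional expectations given any $\sigma$-field containing $(F_0,G_0)$ are defined as usual.

The measure $\Q$ is preserved by the unit time shift and by time reversal, which exchanges $F$ and $G$. Scaling with $\lambda=2$ maps it to $2\Q$. The optimal paths on the windows $[j,k]$ fit together into one path $\gamma:\R\to[0,\infty)$.

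Let $\cG_k$ be generated by $\bL|_{[k,\infty)}$ and $(G_i)_{i\geq k}$. By Lemma \ref{lem: W}(3), for $j\leq k$ and any $R$:
\begin{equation}\label{eq: resample}
\parbox{0.82\textwidth}{the increments of $F_j$ on $[0,R]$ and the restriction $\bL|_{[j,k]}$ are independent of $\cG_k$ together with the remaining increments of $F_j$.}
\end{equation}

\begin{lemma}\label{lem: rec}
Let $U$ be the event that $\gamma$ has a zero. Almost everywhere on $U$, the zero set is unbounded in both directions. Moreover $U\in\cG_k$ for every $k$, up to null sets.
\end{lemma}
\begin{proof}
Let $p(t)$ be the measure of the event that $\gamma$ has a last zero and that it lies in $[0,t)$. This is finite by Lemma \ref{lem: loc}. Shift invariance gives $p(8)=8p(1)$, and scaling gives $p(8)=2p(1)$. So $p(1)=0$. Together with time reversal, this proves the first claim.

Call $x>0$ \emph{attracted} if, for some integer $k>0$, some path from $(x,0)$ attaining $\cL^0_{0,k}\dia G_k(x)$ touches the boundary. If $x$ is attracted, then so is any $x'<x$. Indeed, a best path from $x'$ must meet the touching path no later than the touching time, and may follow it from there. Let $\xi^+$ be the supremum of the attracted points, or $0$ if there are none. It is $\cG_0$-measurable. Define $\xi^-$ by time reversal. By the first claim and uniqueness of $\gamma$, both $\xi^\pm$ are at least $\gamma(0)$ on $U$, and both are at most $\gamma(0)$ off $U$.

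Let $H^\pm(x)=\Q(\xi^\pm>x\mid F_0=f,\,G_0=g)$. These functions of $x$ are nonincreasing and right continuous. Since $\gamma(0)$ is the maximizer $\tau(f,g)$ of $f+g$, almost everywhere
\begin{equation}\label{eq: H}
x<\tau(f,g)<x'\quad\Longrightarrow\quad H^+(x')\leq H^-(x)\ \text{ and }\ H^-(x')\leq H^+(x).
\end{equation}
Fix $R$, and fix the increments of $f$ and $g$ beyond $R$. By \eqref{eq: resample} and its time reversal, $H^+=H^+(\cdot;g)$ now depends only on $g$, and $H^-=H^-(\cdot;f)$ depends only on $f$.

Let $g,g'$ have independent Brownian increments on $[0,R]$, and let $0<x_0<x_2<R$. Since $g-g'$ is nowhere monotone, there are $x_0<z_1<x_1<z_2<x_2$ with $g(z_2)-g(z_1)<g'(z_2)-g'(z_1)$. Give $f$ spikes at $z_1$ and $z_2$, with $f(z_1)-f(z_2)$ strictly between these two numbers. This produces a set of $f$ of positive probability for which $\tau(f,g)\in(x_0,x_1)$ and $\tau(f,g')\in(x_1,x_2)$. By \eqref{eq: H},
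\[
H^+(x_0;g)\geq H^-(x_1;f)\geq H^+(x_2;g').
\]
Let $x_2\downarrow x_0$, and exchange the roles of $g$ and $g'$. We find that $H^+(x_0)$ depends only on the increments beyond $R$. This holds for all large $R$, so $H^+(x_0)$ is deterministic by Lemma \ref{lem: W}(4).

Scaling gives $H^+(x)=H^+(4x)$, and hence $\xi^+\in\{0,\infty\}$ almost everywhere. Thus $U=\{\xi^+=\infty\}\in\cG_0$ up to null sets. As $U$ is shift invariant, the same holds for every $\cG_k$.
\end{proof}

\begin{proposition}\label{prop: L1}
As $w\to0$, we have $\Q\big[\,|\nu_w(\gamma|_{[0,1]})-\ell_0(\gamma|_{[0,1]})|\,\big]\to0$.
\end{proposition}
\begin{proof}
Let $d_k=\nu_1(\gamma|_{[k,k+1]})-\ell_0(\gamma|_{[k,k+1]})$, and let $c_k$ be the indicator that $\gamma$ has a zero in $[k,k+1]$. Both are integrable, and $\Q[d_0]=0$, by Lemmas \ref{lem: loc} and \ref{lem: means}. On $U$ we have $\sum_{k\geq0}c_k=\infty$, so the shift is conservative there. By Hopf's ratio ergodic theorem \cite[Section 2.2]{Aa}, the limit
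\[
\phi=\lim_{K\to\infty}\frac{d_0+\dots+d_{K-1}}{c_0+\dots+c_{K-1}}
\]
exists almost everywhere on $U$, and equals the analogous backward limit. Moreover $\Q[d_0\mathbf 1_V]=\Q[\phi c_0\mathbf 1_V]$ for every invariant $V\subseteq U$. Set $\phi=\infty$ off $U$.

We claim that $\phi$ is constant. Resample $\bL|_{[-n,n]}$ and the increments of $F_{-n}$ on $[0,R]$ as in \eqref{eq: resample}, keeping $\cG_n$ fixed. By Lemma \ref{lem: rec}, this does not affect whether $U$ occurs. If it occurs, then the old and new optimal paths meet after time $n$, because the one on the right later visits the boundary. By uniqueness they coincide from then on. So only finitely many of the $c_k$ and $d_k$ with $k\geq0$ change, and $\phi$ is unaltered.

Thus, for bounded $\chi$, the conditional expectation of $\chi(\phi)$ given $(F_{-n},\bL|_{[-n,n]},G_n)$ depends neither on $\bL|_{[-n,n]}$ nor on the increments of $F_{-n}$ on $[0,R]$. By time reversal, it does not depend on the increments of $G_n$ on $[0,R]$ either. It is constant by Lemma \ref{lem: W}(4), and the claim follows from martingale convergence.

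By Lemma \ref{lem: means} and (D3), $U$ has positive measure. Hence its complement is null, and $\phi=\Q[d_0]/\Q[c_0]=0$. So $d_0$ integrates to zero against every bounded invariant function. By the Hahn--Banach theorem, $d_0$ lies in the $L^1(\Q)$-closure of the coboundaries of the shift. Therefore $\Q[\,|d_0+\dots+d_{K-1}|\,]=o(K)$. By (D4),
\[
K^{-1}\,\Q\big[\,|\nu_1(\gamma|_{[0,K]})-\ell_0(\gamma|_{[0,K]})|\,\big]\longrightarrow0,
\]
and Lemma \ref{lem: means} extends this to real $K$. Now rescale $[0,K]$ to $[0,1]$, and put $w=K^{-2/3}$. The integrand gains a factor $K^{2/3}$ and the measure a factor $K^{1/3}$, so the last expression is exactly the one in the statement.
\end{proof}

\subsection{Fixed endpoints}
The next lemma bounds the law of a short piece of a point-to-point geodesic by a multiple of $\Q$, uniformly in the duration of the piece.

\begin{lemma}\label{lem: transfer}
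Fix $\rho\in\R$ and $x,y>0$, and let $\gamma^\rho$ be the $\cL^\rho$-geodesic from $(x,0)$ to $(y,1)$. For any $\eta,\delta>0$ there are an event $E$ with $\PP(E)>1-\delta$ and constants $C,n_0$ with the following property. Let $n\geq n_0$, let $I\subseteq[\eta,1-\eta]$ be an interval of length $1/n$, and let $\Theta\geq0$ be a Borel function of $\bL|_I$ and a path on $I$. Then
\[
\E\big[\mathbf 1_E\,\Theta(\gamma^\rho|_I)\big]\leq C\,\Q\Big[\sup_\zeta\Theta(\zeta)\Big],
\]
where $(f,g)$ and $\bL|_I$ have law $\W\otimes\PP$, and $\zeta$ ranges over the optimal paths for $f\dia\cL^\rho_I\dia g$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem: loc}(1), we can choose a constant $C_0$ such that the set $\mathcal K$ of pairs $(f^*,g^*)$ with
\[
f^*(b)+g^*(b')-(b-b')^2\leq C_0-(b+b')^{1/4}\qquad\text{for all }b,b'\geq0
\]
has $0<\W(\mathcal K)<\infty$. By \eqref{eq: shape}, we can choose $R$ so that with probability at least $1-\delta/2$, we have $\gamma^\rho<R$ and
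\[
\cL^\rho_{0,t}(x,R)+\cL^\rho_{t,1}(R,y)\leq\cL^\rho_{0,1}(x,y)-C_0-2\qquad\text{for all }t\in[\eta,1-\eta].
\]

Let $\beta_1,\beta_2$ be independent Brownian motions with variance $2$ and drift $-2\rho$. In this proof, put $F_t=\beta_1\dia\cL^\rho_{0,t}$ and $G_t=\cL^\rho_{t,1}\dia\beta_2$. Condition on $\bL$, in the event just described. With positive probability, $\beta_1$ and $\beta_2$ have spikes at $x$ and $y$ such that, for $z\leq R$ and $t\in[\eta,1-\eta]$, the suprema defining $F_t(z)$ and $G_t(z)$ are attained in prescribed small neighbourhoods of $x$ and $y$. Let $T$ be the best value of a path on $[0,1]$ between these neighbourhoods. By Lemma \ref{lem: stable}(1), a path attaining it follows $\gamma^\rho$ on $[\eta,1-\eta]$. So for all $t\in[\eta,1-\eta]$,
\begin{equation}\label{eq: good}
(F_t+G_t)(\gamma^\rho(t))=\max_{[0,R]}(F_t+G_t)=T,\qquad (F_t+G_t)(R)\leq T-C_0-1,
\end{equation}
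and each piece $\gamma^\rho|_{[s,t]}$ in this range has value $T$ for the profiles $F_s,G_t$.

Let $I=[s,t]$. Define $\widehat F,\widehat G$ to equal $F_s,G_t$ on $[0,R]$, and to have increments $(f^*,g^*)\in\mathcal K$ after $R$. We claim that for large $n$, uniformly in $I$ and $(f^*,g^*)$, the path $\gamma^\rho|_I$ is optimal for $\widehat F\dia\cL_I^\rho\dia\widehat G$. Endpoints $z,z'\leq R$ give at most $T$, by \eqref{eq: good}. Otherwise write $z=a+b$ and $z'=a'+b'$, where $a=\min(z,R)$ and $a'=\min(z',R)$. Then $(z-z')^2\geq(a-a')^2+(b-b')^2$, so $\widehat F(z)+\cL^\rho_I(z,z')+\widehat G(z')$ is at most
\[
\Big[F_s(a)+G_t(a')-n(a-a')^2\Big]+\Big[C_0-(b+b')^{1/4}+Mn^{-1/4}\log^2(2+z+z')\Big].
\]
One of $a,a'$ equals $R$. So by \eqref{eq: good} and uniform continuity, the first bracket is at most $T-C_0-1+o(1)$. The second is at most $C_0+o(1)$. This proves the claim.

Let $E'$ be the event that this optimality holds for all $n\geq n_0$, and that $|\overline F_t(R)|,|\overline G_t(R)|\leq C_1$ for all $t\in[\eta,1-\eta]$. For large $n_0,C_1$ and small $c>0$, the event $E=\{\PP(E'\mid\bL)\geq c\}$ has probability greater than $1-\delta$.

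Sample $(f^*,g^*)$ independently from $\W$ conditioned on $\mathcal K$. By Proposition \ref{prop: known}(3) and (4), $\overline F_s$ and $\overline G_t$ are Brownian motions with drift $-2\rho$, independent of each other and of $\bL|_I$. On $[0,R]$, their density with respect to driftless Brownian motions is bounded where $|\overline F_s(R)|,|\overline G_t(R)|\leq C_1$. By Lemma \ref{lem: W}(3), the joint law of the increments of $(\widehat F,\widehat G)$ and $\bL|_I$, restricted to $E'$, is therefore at most a constant multiple of $\W\otimes\PP$. Since $\E[\mathbf 1_E\Theta(\gamma^\rho|_I)]\leq c^{-1}\E[\mathbf 1_{E'}\Theta(\gamma^\rho|_I)]$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: local time}]
By translation and scaling we may take $u=(x,0;y,1)$. This replaces the rational points in (2) by another countable dense set, which makes no difference below. Let $\gamma_i$ be the restriction of $\gamma^\rho$ to $[(i-1)/n,i/n]$. By Lemma \ref{lem: stable} and (D4), $\ell_\rho(u)$ and all the $\ell_\rho(\gamma_i)$ exist, and $\ell_\rho(u)=\sum_i\ell_\rho(\gamma_i)$.

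We apply Lemma \ref{lem: transfer} to the functionals
\[
\Theta_1=|\nu_w-\ell^+_\rho|,\qquad\Theta_2=|\ell^+_\sigma-\ell^+_\rho|+|\ell^-_\sigma-\ell^+_\rho|,\qquad\Theta_3=n^{-2/3}\,\mathbf 1(\zeta\text{ has a zero}).
\]
For $\Theta_1$ we fix $\kappa\in(0,1)$ and take $n=\lfloor(\kappa/w)^{3/2}\rfloor$. The endpoints of $\gamma^\rho$ are positive. So if $\eta$ is small and $n$ is large, then by \eqref{eq: wander} and (D3), with probability at least $1-\delta$ all three functionals vanish on every block not contained in $[\eta,1-\eta]$.

Rescale a block to have unit duration. Each functional gains a factor $n^{-2/3}$ and the measure gains a factor $n^{-1/3}$, which together cancel the number of blocks. The parameters $\rho,\sigma,w$ become $\rho n^{-1/3},\sigma n^{-1/3},wn^{2/3}$, which converge to $0,0,\kappa$. By Lemma \ref{lem: loc}(1) and compactness, the optimal paths converge to the unique optimal path $\gamma$ for $f\dia\cL^0_{0,1}\dia g$. The derivatives converge to $\ell_0(\gamma)$ by (D1). The occupation times converge because $\gamma$ spends zero time at $\kappa$, by Lemma \ref{lem: W}(2). Finally, by Lemma \ref{lem: loc}, (D2) and (D3), all the integrands are dominated by $(C_\kappa+2Z_{0,1}(\cL^2,\cL^1))\mathbf 1_{A_m}$. Summing over the blocks in $[\eta,1-\eta]$, we obtain
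\begin{equation}\label{eq: three}
\limsup\ \E\Big[\mathbf 1_E\sum_i\Theta_j(\gamma_i)\Big]\leq
\begin{cases}C\,\Q[\,|\nu_\kappa(\gamma)-\ell_0(\gamma)|\,]&\text{if }j=1,\\ 0&\text{if }j=2,\\ C\int_0^\infty\PP(A_m)\,dm&\text{if }j=3.\end{cases}
\end{equation}
Neither $C$ nor $E$ depends on $\kappa$. Letting $\kappa\to0$ and using Proposition \ref{prop: L1}, and then letting $\delta\to0$, shows that $\nu_w(\gamma^\rho)\to\ell_\rho(u)$ in probability.

\emph{Proof of (1).} Convex functions are integrals of their derivatives, so it remains to show that $\cL^r(u)\to\cL^{-\infty}(u)$ as $r\to-\infty$. By monotonicity, scaling and Proposition \ref{prop: known}(7), we have $\cL^r(0,a;0,b)\downarrow\cL^{-\infty}(0,a;0,b)$ for rational $a<b$. This extends to all $a<b$, because for rational $a'<a$ and $b'>b$,
\[
\cL^r(0,a;0,b)\leq\cL^r(0,a';0,b')-\cL^{-\infty}(0,a';0,a)-\cL^{-\infty}(0,b;0,b').
\]
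By \eqref{eq: shape} and Dini's theorem, $Z_{0,1}(\cL^r,\cL^{-\infty})\to0$. Now apply Lemma \ref{lem: max} and the last statement of Theorem \ref{thm: main}.

\emph{Proof of (2).} Suppose that the pieces of $\zeta$ have endpoints $u_1,\dots,u_k$. By what we have already proved, the quantity being maximized is $\sum_j\big(\cL^\sigma(u_j)+(\rho-\sigma)\ell_\sigma(u_j)\big)$. By convexity this is at most $\sum_j\cL^\rho(u_j)\leq\cL^\rho(u)$.

Conversely, let $u_i$ be the endpoints of $\gamma_i$. Using the tangent line at $\rho$, for any choice of $l_i\in[\ell_\sigma^-(u_i),\ell^+_\sigma(u_i)]$ we have
\[
\cL^\rho(u)=\sum_i\cL^\rho(u_i)\leq\sum_i\big(\cL^\sigma(u_i)+(\rho-\sigma)l_i\big)+|\rho-\sigma|\sum_i\Theta_2(\gamma_i).
\]
Approximate the breakpoints by rational points off the boundary. By continuity and (D1), the supremum in (2) is at least $\cL^\rho(u)-|\rho-\sigma|\sum_i\Theta_2(\gamma_i)$. The last sum tends to $0$ in probability by \eqref{eq: three}.

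\emph{Proof of (3).} By \eqref{eq: three}, the number of blocks which contain a zero, divided by $n^{2/3}$, is tight. So the dimension is at most $2/3$.

For the lower bound, (D3) and (D4) show that $r\mapsto\ell_\rho(\gamma^\rho|_{[0,r]})$ is nondecreasing, and is locally constant off the zero set. By (D2),
\[
\ell_\rho(\gamma_i)\leq n^{-1/3}Z_{(i-1)/n,\,i/n}\big(\cL^{\rho+n^{1/3}},\cL^\rho\big).
\]
By scaling and \eqref{eq: shape}, the right side has $L^k$ norm $O(n^{-2/3})$ for every $k$. The Borel--Cantelli lemma then shows that our function is H\"older continuous of every order less than $2/3$. When it is not constant, the mass distribution principle gives dimension at least $2/3$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aa} J. Aaronson. \emph{An introduction to infinite ergodic theory}. Amer. Math. Soc., 1997.
\bibitem{AB} D. Aldous and A. Bandyopadhyay. A survey of max-type recursive distributional equations. \emph{Ann. Appl. Probab.} 15, 2005.
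\bibitem{BBCS} J. Baik, G. Barraquand, I. Corwin, and T. Suidan. Pfaffian Schur processes and last passage percolation in a half-quadrant. \emph{Ann. Probab.} 46, 2018.
\bibitem{BBCSb} J. Baik, G. Barraquand, I. Corwin, and T. Suidan. Facilitated exclusion process. In \emph{Computation and combinatorics in dynamics, stochastics and control}, Abel Symp. 13, Springer, 2018.
\bibitem{BR00} J. Baik and E. Rains. Limiting distributions for a polynuclear growth model with external sources. \emph{J. Stat. Phys.} 100, 2000.
\bibitem{BR01a} J. Baik and E. Rains. Algebraic aspects of increasing subsequences. \emph{Duke Math. J.} 109, 2001.
\bibitem{BR01b} J. Baik and E. Rains. The asymptotics of monotone subsequences of involutions. \emph{Duke Math. J.} 109, 2001.
\bibitem{BC} G. Barraquand and I. Corwin. Stationary measures for the log-gamma polymer and KPZ equation in half-space. \emph{Ann. Probab.} 51, 2023.
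\bibitem{BW} G. Barraquand and S. Wang. An identity in distribution between full-space and half-space log-gamma polymers. arXiv:2108.08737.
\bibitem{BGH} E. Bates, S. Ganguly, and A. Hammond. Hausdorff dimensions for shared endpoints of disjoint geodesics in the directed landscape. \emph{Electron. J. Probab.} 27, 2022.
\bibitem{DOV} D. Dauvergne, J. Ortmann, and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.
\bibitem{DV} D. Dauvergne and B. Vir\'ag. The scaling limit of the longest increasing subsequence. arXiv:2104.08210.
\bibitem{DZ24} D. Dauvergne and L. Zhang. Characterization of the directed landscape from the KPZ fixed point. arXiv:2412.13032.
\bibitem{DZ26} D. Dauvergne and L. Zhang. The directed landscape in half-space. arXiv:2604.10020.
\bibitem{ES} B. Efron and C. Stein. The jackknife estimate of variance. \emph{Ann. Statist.} 9, 1981.
\bibitem{GZ} S. Ganguly and L. Zhang. Fractal geometry of the space-time difference profile in the directed landscape via construction of geodesic local times. arXiv:2204.01674.
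\bibitem{GM} E. Gwynne and J. Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70, 2020.
\bibitem{He} J. He. Shift invariance of half space integrable models. \emph{Probab. Theory Related Fields} 194, 2026. arXiv:2205.13029.
\bibitem{HP} Z. Himwich and S. Parekh. The directed landscape is a black noise. arXiv:2404.16801.
\bibitem{IMS} T. Imamura, M. Mucciconi, and T. Sasamoto. Solvable models in the KPZ class: approach through periodic and free boundary Schur measures. arXiv:2204.08420.
\bibitem{K85} M. Kardar. Depinning by quenched randomness. \emph{Phys. Rev. Lett.} 55, 1985.
\bibitem{Lou} Y. Lou. Invariance in half-space last passage percolation and directed polymers. arXiv:2610.37694.
\bibitem{NRY} J. Najnudel, B. Roynette, and M. Yor. \emph{A global view of Brownian penalisations}. MSJ Memoirs 19, 2009.
\bibitem{SS} O. Schramm and S. Smirnov. On the scaling limits of planar percolation. \emph{Ann. Probab.} 39, 2011.
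\bibitem{Sy} F. Syed. From the persymmetric to the half-space Airy sheet. arXiv:2612.06261.
\bibitem{Wi} D. Williams. Path decomposition and continuity of local time for one-dimensional diffusions, I. \emph{Proc. London Math. Soc.} 28, 1974.
\bibitem{Zc} Xincheng Zhang. TASEP in half-space. arXiv:2409.09974.
\bibitem{Zy} Xinyi Zhang. Convergence of half-space last passage percolation away from the boundary to the directed landscape. arXiv:2602.17992.
\end{thebibliography}
\end{document}
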